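\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmM}{Multisection Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{exmp}[lem]{Example}
\newtheorem{rema}[lem]{Remark}
\newtheorem{quest}{Question}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calj}{\mathcal{J}}
\newcommand{\conf}{\mathsf{Conf}}
\newcommand{\fconf}{\mathsf{FConf}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent{\sl Step #1.} {\it #2}}

\title[Unbounded negativity of $J$-complex curves]{Unbounded Negativity of $J$-complex Curves\\[3pt]
in Lipschitz-Continuous Structures}
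\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Lipschitz-continuous almost K\"ahler structure on a rational surface which has smooth connected $J$-complex curves of arbitrarily negative self-intersection. The analogue of the Bounded Negativity Conjecture is therefore false in the class of structures for which Ivashkovich and Shevchishin proved positivity of intersections and the genus formula. We also disprove the symplectic version of the conjecture: every closed symplectic four-manifold has a blow-up in which, for one fixed symplectic form, connected symplectic surfaces have unbounded negative self-intersection. Both results come from a construction of multivalued sections of a line bundle over a surface of fixed genus, with Lipschitz bounds independent of the number of values.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
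\tableofcontents

\section{Introduction}

An almost K\"ahler structure on a closed four-manifold $X$ consists of a symplectic form $\omega$ and a compatible almost complex structure $J$. Compatibility means that $\omega(\cdot,J\cdot)$ is a Riemannian metric. In this paper $\omega$ is always smooth, while $J$ may be only Lipschitz-continuous. By a $J$-complex curve we mean the image of a non-constant $J$-holomorphic map from a closed connected Riemann surface.

Ivashkovich and Shevchishin \cite{IS} showed that for Lipschitz $J$ these curves have the local properties of ordinary complex curves. They admit primitive parameterizations. Two distinct curves meet in finitely many points, each of positive index. A curve $C$ of geometric genus $g$ satisfies the Genus Formula
\begin{equation}\label{genus}
C^2=c_1(X)[C]+2g-2+2\delta+2\varkappa ,
\end{equation}
where $\delta,\varkappa\ge0$ count its self-intersections and cusps.

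A basic global question about curves on surfaces is the \emph{Bounded Negativity Conjecture}. It asserts that on every smooth complex projective surface the self-intersection numbers of irreducible curves are bounded from below, see \cite{Hb,BHK}. As far as we know it is open even for rational surfaces. Since \eqref{genus} and positivity of intersections are the usual tools for studying negative curves, one may ask whether the conjecture holds for $J$-complex curves. We show that it does not.

\subsection{Unbounded negativity in a single structure}
Our first result gives infinitely many curves for one and the same $J$.

\begin{thmA}
There is a smooth rational projective surface $(X,J_0)$ with the following property. For every K\"ahler form $\omega$ on $X$ and every $\eps>0$ there exist a Lipschitz-continuous $\omega$-compatible almost complex structure $J$ with $\|J-J_0\|_{\calc^0}<\eps$ and smooth connected embedded $J$-complex curves $C_1,C_2,\dots$ such that
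\[
C_i^2\longrightarrow-\infty .
\]
The structure $J$ is $\calc^\infty$-smooth outside a compact bordered $J_0$-complex curve.
\end{thmA}

All the results of \cite{IS} apply to this $J$. So does Gromov compactness. Hence bounded negativity is not a consequence of these properties, even on a rational surface.

\subsection{Symplectic surfaces}
One can also fix only $\omega$ and ask for a lower bound on the self-intersection of connected embedded symplectic surfaces. Such a bound would imply the algebraic conjecture for smooth curves. It fails near every symplectic surface of large genus and positive square, after a few blow-ups.

\begin{thmB}
There is an integer $h\ge2$ with the following property. Let $F$ be a closed connected symplectic surface of genus $g(F)\ge h$ and with $F^2=1$ in a symplectic four-manifold. Let $(X,\omega)$ be obtained by two sufficiently small blow-ups centered on $F$. Then $(X,\omega)$ contains closed connected embedded symplectic surfaces $C_i$ such that
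\[
C_i^2\longrightarrow-\infty\qquad\text{and}\qquad
C_i^2\le-\frac{g(C_i)-1}{5\,(g(F)-1)} .
\]
\end{thmB}

\begin{corC}
Every closed symplectic four-manifold has a symplectic blow-up at finitely many points which contains connected embedded symplectic surfaces of arbitrarily negative self-intersection.
\end{corC}

It matters here that the form is fixed. If it may vary with the surface, the negative sections of Hirzebruch surfaces already give examples in $S^2\times S^2$.

\subsection{Multisection Theorem}
Theorems A and B are deduced from one statement, which is the core of the paper. Throughout, $N$ is an odd positive integer and
\begin{equation}\label{kmm}
x=2^N-1,\qquad k=5x+2,\qquad m'=4x+2,\qquad m''=3x+1 .
\end{equation}
These numbers satisfy
\begin{equation}\label{pyth}
k^2-m'^2-m''^2=k-m'-m''=-(2x+1).
\end{equation}
A \emph{smooth $k$-valued section} of a line bundle is given locally by an unordered collection of $k$ smooth sections, called its \emph{branches}.

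Let $B$ be a closed connected oriented surface and $L\to B$ a complex line bundle of degree $n\ge1$. Fix a metric on $B$, and a metric and a connection $\nabla$ on $L$. Let $D_1',\dots,D_n',D_1'',\dots,D_n''$ be disjoint closed discs in $B$. Suppose that near each of them we are given a trivialization of $L$ and an orientation-preserving complex coordinate $\zeta$ in which the disc is $\{|\zeta|\le1\}$.

\begin{thmM}
For every $n$ there is an integer $h_n$ such that the following holds whenever $g(B)\ge h_n$. There is a constant $C$, independent of $N$, and for every odd $N$ a smooth $k$-valued section $W$ of $L$ with these properties.

\smallskip\noindent{\bf (a)} Over each disc $D'_i$ the branches of $W$ are
\[
a'_1\zeta,\ \dots,\ a'_{m'}\zeta,\qquad b'_1,\ \dots,\ b'_{k-m'} .
\]
The constants are pairwise distinct, do not depend on the disc, and satisfy $|a'_l|<2<|b'_l|\le C$. The same holds over the discs $D_i''$, with $m''$ in place of $m'$ and with constants $a''_l,b''_l$.

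\smallskip\noindent{\bf (b)} Outside the interiors of the discs the branches take pairwise distinct values, and any two of them satisfy
\begin{equation}\label{lip}
|w|+|\nabla w|\le C,\qquad |\nabla(w-w')|\le C\,|w-w'| .
\end{equation}
\end{thmM}

Thus the graph of $W$ is an unramified cover of $B$ whose only singularities in $L$ are $2n$ ordinary multiple points. Blowing them up gives an embedded surface of square $-n(2x+1)$. Two things are uniform in $N$. The genus is, and this gives Theorem B. The constant in \eqref{lip} is too, and this gives the Lipschitz regularity in Theorem A.

\begin{exmp}\label{ex-line}
The first case of \eqref{kmm} is $(k,m',m'')=(7,6,4)$. A plane curve of degree $7$ with points of multiplicities $6$ and $4$ contains the line $F$ through them, by B\'ezout's theorem. In the same way, the surfaces that we build near a curve $F$ have negative intersection number with the strict transform of $F$. So $F$ cannot stay holomorphic in their presence. For this reason the proof of Theorem A uses infinitely many different curves $F$.
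\end{exmp}

\subsection{Notes}
{\sl 1.} For the history of the Bounded Negativity Conjecture see \cite{Hb,BHK}. It is false in positive characteristic, even for rational surfaces \cite{CD}. Over $\cc$ one has a lower bound for $C^2$ which is linear in the genus of $C$, see \cite{Mi,Ha}. The surfaces of Theorem B have exactly this order of growth.

\smallskip\noindent{\sl 2.} Negative curves of tamed structures on small rational and on minimal ruled surfaces were studied by W.~Zhang \cite{Zh}. A bound depending only on $\omega$ was announced for rational and ruled manifolds in the preprint \cite{Df}. It would have implied the algebraic conjecture for these surfaces, which the later literature continues to treat as open. Theorems A and B show that there is no such bound. Some other global bounds do extend to almost complex manifolds, for instance the quadratic bound for the genus in terms of area \cite{Z}.

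\smallskip\noindent{\sl 3.} Several ingredients are borrowed. The passage from relations in braid groups to symplectic and pseudoholomorphic curves goes back to Rudolph and Moishezon, see \cite{Ru,Or,KK}. Bounding commutator length by doing many operations at once in a telescoping product is an idea of Mather \cite{Ma}, developed in \cite{BIP}. Section \ref{s-cap} is a self-similar version of it which keeps Lipschitz bounds. The automorphism used in Section \ref{s-A} is due to McMullen \cite{Mc}.

\smallskip\noindent{\sl 4.} We do not settle the conjecture for integrable structures, and we do not obtain a smooth $J$ in Theorem A. We have not computed the constants $h_n$.

\section{Configurations with Slots}

\subsection{Winding numbers}
Let $\conf_{a,b}$ be the space of pairs of disjoint subsets of $\cc$ with $a$ and $b$ elements. We call the elements of the first subset \emph{points}, those of the second \emph{slots}, and both kinds \emph{members}. In the space $\fconf_{a,b}$ each slot $s$ carries in addition a \emph{frame} $f_s\in\cc^*$. The group $\cc^*$ acts by multiplying all members and frames.

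For a loop in $\fconf_{a,b}$ let $\nu=(\nu_{pp},\nu_{ps},\nu_{ss},\nu_f)$ be the winding numbers of the functions
\begin{equation}\label{four}
\prod_{p\ne p'}(p-p'),\qquad\prod_{p,s}(p-s),\qquad\prod_{s\ne s'}(s-s'),\qquad\prod_sf_s .
\end{equation}
Here $p,p'$ run over points, $s,s'$ run over slots, and pairs are ordered. For a loop in $\conf_{a,b}$ the last entry is omitted.

Suppose that $a'$ points and $b'$ slots in the unit disc make one full rigid turn about the origin, together with their frames, while the other members rest outside this disc. Then
\begin{equation}\label{turn}
\nu=\big(a'(a'-1),\ a'b',\ b'(b'-1),\ b'\big).
\end{equation}
Likewise, multiplying a loop by a function of winding number $d$ adds $d\cdot(a(a-1),ab,b(b-1),b)$ to $\nu$.

\begin{lem}\label{bound}
Let $a,b\ge2$. Consider finitely many smooth loops in $\conf_{a,b}$ or in $\fconf_{a,b}$ whose vectors $\nu$ add up to zero. Then they are the oriented boundary values of a smooth map from a compact connected oriented surface. Every genus above some bound can be used, and the bound depends only on the free homotopy classes of the loops.
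\end{lem}

\begin{proof}
Encode the points and the slots by the monic polynomials having them as roots. Encode the frames by the polynomial $f$ of degree less than $b$ with $f(s)=f_s$. Our space becomes the complement, in an affine space, of the zero sets of the polynomials \eqref{four}. These zero sets are distinct and irreducible, being the images of the irreducible varieties $\{p_1=p_2\}$, $\{p_1=s_1\}$, $\{s_1=s_2\}$ and $\{f(s_1)=0\}$.

The first homology group of the complement of an affine hypersurface is freely generated by the meridians of its components. Hence $\nu$ is injective on it, and the sum of our loops is homologous to zero. Join the loops to a base point. Their product is then a product of commutators, and this gives the required map. Further handles can be mapped to a point.
\end{proof}

\subsection{Stacks}
Let $c_1,\dots,c_r$ be configurations without frames and let $\kappa_1,\dots,\kappa_{r-1}$ be positive numbers, called \emph{scales}. Let $W_r$ be the set of points of $c_r$, and for $i<r$ put
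\[
W_i=\{\text{points of }c_i\}\ \cup\bigcup_{s\text{ a slot of }c_i}(s+\kappa_iW_{i+1}).
\]
We call $W_1$ the \emph{stack} of $c_1,\dots,c_r$. The slots of $c_r$ stay empty. All slots of $c_i$ receive the same set, so the stack makes sense in families in which slots get permuted.

\begin{lem}\label{stack}
Let $c_1,\dots,c_r$ depend smoothly on a point of a Riemannian surface. Suppose that all members have modulus at most $R$ and differential at most $D$. Suppose also that the members of $c_i$ are at mutual distance at least $d_i$, and that
\[
\kappa_i\le\tfrac12,\qquad 8R\kappa_i\le d_i\qquad(i<r).
\]
Then the branches of the stack are pairwise distinct and satisfy
\[
|w|\le2R,\qquad|dw|\le2D,\qquad|d(w-w')|\le\frac{8D}{\min d_i}\,|w-w'| .
\]
\end{lem}

\begin{proof}
We prove this for $W_i$ by descending induction. The first two bounds follow from $\kappa_i\le\frac12$. If $w$ and $w'$ lie in the same slot of $c_i$, then $w-w'$ is $\kappa_i$ times a difference of branches of $W_{i+1}$, and the inductive hypothesis applies. Otherwise they lie within $2R\kappa_i$ of two different members of $c_i$. Then $|w-w'|\ge d_i/2$, while $|d(w-w')|\le4D$.
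\end{proof}

The point of the lemma is that the bounds do not depend on $r$.

\section{A Self-Similar Relation of Bounded Genus}\label{s-cap}

\subsection{Levels and blocks}
For $\eta_1,\eta_2\in S^1$ let $c(\eta_1,\eta_2)\in\conf_{1,2}$ be the configuration with the point $0$ and the slots $\eta_1$ and $\eta_2/2$. We call it a \emph{level}. Its members are at mutual distance at least $\frac12$.

For $0<\delta\le\frac1{16}$ let $T_N$ be the stack of $N$ copies of $c(1,1)$, with all scales equal to $\delta$. By Lemma \ref{stack} it consists of $x=2^N-1$ distinct numbers of modulus at most $2$. The stack of $N$ copies of $c(\eta,\eta)$ is $\eta T_N$.

We use two loops of levels,
\[
\gamma(\eta)=c(\eta^{-1},\eta^2),\qquad\alpha(\eta)=c(\eta^2,\eta^{-1}),\qquad\eta\in S^1 .
\]
For $0<t\le\frac1{10}$ insert $t\alpha(\eta)$ into both slots of $\gamma(\eta)$. The result is a loop $\Lambda_t(\eta)$ in $\conf_{3,4}$, which we call the \emph{block}. With $s_1=\eta^{-1}$ and $s_2=\eta^2/2$, it has
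\[
\text{points }\ 0,\ s_1,\ s_2\qquad\text{and slots }\ s_i+t\eta^2,\ \ s_i+\tfrac t2\eta^{-1}\quad(i=1,2).
\]
Its members are at mutual distance at least $t/2$. Two consecutive levels $\gamma(\eta),\alpha(\eta)$ of a stack with scales $\delta$ can be replaced by the single configuration $\Lambda_\delta(\eta)$ with scale $\delta^2$. This does not change the stack.

\begin{lem}\label{block}
The loop $\Lambda_t$ has $\nu=0$.
\end{lem}

\begin{proof}
The functions $s_1$, $s_2$, $s_1-s_2$ have winding numbers $-1$, $2$, $-1$. The offsets $t\eta^2$, $\frac t2\eta^{-1}$ and their difference have winding numbers $2$, $-1$, $2$. For members in different groups the offsets do not affect the winding number of the difference. Therefore
\begin{align*}
\nu_{pp}&=2(-1+2-1)=0,\\
\nu_{ps}&=2(-1+2)+2(2-1)+4(-1)=0,\\
\nu_{ss}&=2\big(2\cdot2+4(-1)\big)=0 .
\end{align*}
In $\nu_{ps}$ the three terms come from the point $0$, from the points $s_i$ with their own slots, and from the points $s_i$ with the other slots.
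\end{proof}

\subsection{The cap}
The next proposition fills in a braid on $2x+1$ strands by a surface whose genus does not depend on $x$.

\begin{prop}\label{cap}
There are a compact connected orientable Riemannian surface $\Sigma$, whose boundary is a circle with parameter $\eta\in S^1$, and numbers $R\ge2$ and $0<\delta_0\le\frac1{32}$ with the following property. For every $0<\delta\le\delta_0$ there is a constant $C$ such that for every odd $N$ the loop
\begin{equation}\label{caploop}
\{0\}\ \cup\ \big(\eta^{-1}+\delta\eta\,T_N\big)\ \cup\ \big(\tfrac12\eta^2+\delta\eta\,T_N\big)
\end{equation}
extends to a smooth $(2x+1)$-valued function on $\Sigma$ with pairwise distinct branches satisfying
\[
|w|\le2R,\qquad|dw|\le C,\qquad|d(w-w')|\le C|w-w'| .
\]
The extension is independent of the normal coordinate near $\partial\Sigma$.
\end{prop}

\begin{proof}
All maps below are taken independent of the normal coordinate near boundary circles, so that they glue smoothly.

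\step{1}{Filling one block.}
By Lemmas \ref{bound} and \ref{block} the loop $\Lambda_{1/10}$ bounds a smooth map from a compact orientable surface to $\conf_{3,4}$. Let $R\ge2$ bound the moduli of its members, and let $d_*>0$ be a lower bound for their mutual distances. Put $\delta_0=\min\{1/(16R),\,2d_*\}$.

Given $\delta\le\delta_0$, attach a collar carrying the loops $\Lambda_t$, with $t$ decreasing from $\frac1{10}$ to $\delta$. We get a surface $\Sigma_*$, independent of $\delta$, and a map $\Phi:\Sigma_*\to\conf_{3,4}$ with boundary value $\Lambda_\delta$. The members of $\Phi$ have modulus at most $R$ and mutual distance at least $\delta/2$. Note that
\begin{equation}\label{scales}
8R\delta^2\le\delta/2,\qquad 8R\delta\le1/2 .
\end{equation}
Hence Lemma \ref{stack} applies to every stack made of levels with scale $\delta$ and of copies of $\Phi$ with scale $\delta^2$.

\step{2}{A pair of pants.}
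Let $\Pi$ be a disc with two holes. Parameterize its outer circle $\partial_0$ and its inner circles $\partial_1,\partial_2$ counterclockwise by $\eta\in S^1$. There are smooth functions $\chi_1,\chi_2:\Pi\to S^1$ such that $(\chi_1,\chi_2)$ equals $(\eta,\eta)$ on $\partial_0$, $(\eta,1)$ on $\partial_1$ and $(1,\eta)$ on $\partial_2$. Over $\Pi$ take the stack, with scales $\delta$, of the $N+1$ levels
\[
c_0=c(\chi_1^{-1},\chi_1^2),\qquad
c_l=\begin{cases}
c(\chi_1^2\chi_2^{-1},\ \chi_1^{-1}\chi_2^2)&\text{for odd }l,\\[2pt]
c(\chi_1^{-1}\chi_2^2,\ \chi_1^2\chi_2^{-1})&\text{for even }l,
\end{cases}
\qquad1\le l\le N .
\]
On $\partial_0$ these levels are $\gamma(\eta),c(\eta,\eta),\dots,c(\eta,\eta)$. So there the stack is the loop \eqref{caploop}.

\step{3}{Closing the two holes.}
On $\partial_1$ the levels are
\[
\gamma,\alpha,\ \gamma,\alpha,\ \dots,\ \gamma,\alpha .
\]
Their stack is the stack of $(N+1)/2$ blocks $\Lambda_\delta$ with scales $\delta^2$. Glue a copy of $\Sigma_*$ to $\partial_1$, and extend over it by the stack of $(N+1)/2$ copies of $\Phi$.

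On $\partial_2$ the levels are
\[
c(1,1),\ \gamma,\alpha,\ \dots,\ \gamma,\alpha,\ \gamma .
\]
The slots of the last level are empty, so this level may be replaced by the constant point $0$. Glue a second copy of $\Sigma_*$ to $\partial_2$. Extend over it by the stack of $c(1,1)$, of $(N-1)/2$ copies of $\Phi$, and of the point $0$, with scales $\delta,\delta^2,\dots,\delta^2$.

The resulting surface $\Sigma=\Pi\cup\Sigma_*\cup\Sigma_*$ depends neither on $N$ nor on $\delta$. For fixed $\delta$, the stacks are built from a finite list of smooth maps on compact surfaces, and this list does not depend on $N$. Lemma \ref{stack} and \eqref{scales} now give the estimates.
\end{proof}

\section{Proof of the Multisection Theorem}

We first construct a family of framed configurations with two points and five slots in the fibers of $L$. Then we insert $T_N$ into each slot.

Let $\Sigma$, $R$, $\delta_0$ be as in Proposition \ref{cap}, and assume $g(B)\ge n\,g(\Sigma)$. Embed $n$ disjoint copies $\Sigma_1,\dots,\Sigma_n$ of $\Sigma$ into the complement of the discs. Do this so that the parameter $\eta$ runs \emph{against} the boundary orientation of $\Sigma_i$. Trivialize $L$ near each $\Sigma_i$. Let $B_0$ be the closure of the complement of the discs and of the $\Sigma_i$. It is connected and has genus $g(B)-n\,g(\Sigma)$.

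\step{1}{Boundary data.}
Fix configurations $c'\in\conf_{2,4}$ and $c''\in\conf_{1,3}$ in the unit disc. In the local trivializations we prescribe the following elements of $\fconf_{2,5}$.
\begin{itemize}
\item Near $\partial D_i'$: the configuration $\zeta c'$ with frames $\zeta$, and the slot $3$ with frame $1$.
\item Near $\partial D_i''$: the configuration $\zeta c''$ with frames $\zeta$, the point $3$, and the slots $4$, $5$ with frames $1$.
\item Near $\partial\Sigma_i$: the point $0$, and the slots $\eta^{-1}$, $\eta^2/2$ with frames $\eta$. We add the point $2R+2$, and the slots $2R+3$, $2R+4$, $2R+5$ with frames $1$.
\end{itemize}
Orient each circle as the boundary of the removed piece. By \eqref{turn} the first two loops have $\nu=(2,8,12,4)$ and $\nu=(0,3,6,3)$. As a function of $\eta$ the third has $\nu=(0,1,-2,2)$, so with our orientation it has the opposite vector. We get
\begin{equation}\label{balance}
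(2,8,12,4)+(0,3,6,3)+(0,-1,2,-2)=(2,10,20,5).
\end{equation}
By \eqref{turn}, the right hand side corresponds to one rigid turn of a whole configuration in $\fconf_{2,5}$.

\step{2}{Extension over $B_0$.}
Since $\deg L=n$, the bundle $L|_{B_0}$ has a nowhere vanishing section whose winding number in the local trivializations is $1$ along each $\partial\Sigma_i$ and $0$ along the other boundary circles. Divide the boundary data by this section. We obtain $3n$ loops in $\fconf_{2,5}$. By \eqref{balance} their vectors $\nu$ add up to zero. Their free homotopy classes depend neither on $B$ nor on the other data of the theorem.

By Lemma \ref{bound} there is therefore a number $h_n$ such that for $g(B)\ge h_n$ the boundary data extend smoothly over $B_0$. Fix one extension. It depends neither on $N$ nor on $\delta$.

\step{3}{Filling the slots.}
Work in the trivialization of $L|_{B_0}$ chosen in Step 2. Let $d>0$ be the least distance between two members over $B_0$. Fix $\delta\le\delta_0$ such that $8\delta|f_s|\le d$ for all frames over $B_0$. Define $W$ over $B_0$ by keeping the two points and replacing each slot $s$ by the set
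\[
s+\delta f_sT_N .
\]
This gives $5x+2=k$ branches, bounded together with their differentials uniformly in $N$. Two branches coming from different members are at distance at least $d/2$. The difference of two branches in the same slot is a non-zero constant times $f_s$, and $|df_s|/|f_s|$ is bounded. So \eqref{lip} holds over $B_0$.

\step{4}{Extension over the removed pieces.}
Near $\partial D'_i$ the branches have the form stated in (a). Indeed, filling $c'$ gives $4x+2$ distinct numbers $a'_l$ of modulus at most $1+2\delta$, and the remaining branches are constants of modulus at least $3-2\delta$. We extend them over $D'_i$ by the same formulas. The discs $D''_i$ are treated in the same way, and filling $c''$ gives $3x+1$ numbers $a''_l$.

Near $\partial\Sigma_i$ the section $W$ is the union of the loop \eqref{caploop} and of constant branches of modulus at least $2R+2$. Extend the loop by Proposition \ref{cap} and keep the other branches constant. The two groups stay at distance at least $2$ from each other, so \eqref{lip} holds over $\Sigma_i$.

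Passing between our finitely many trivializations, or from $d$ to $\nabla$, changes $C$ only by a factor independent of $N$. The theorem is proved. \qed

\section{Negative Symplectic Surfaces}

\subsection{Proof of Theorem B}
Put $h=\max\{h_1,2\}$. At the two centers choose Darboux coordinates $(\zeta,w)\in\cc^2$ in which $F=\{w=0\}$. Identify a neighborhood of $F$ with a neighborhood of the zero section of its normal bundle $L$, which has degree $1$. We may assume that over two small discs $D',D''\subset F$ around the centers this identification is given by the Darboux charts. After rescaling $\zeta$ these discs are $\{|\zeta|\le1\}$.

Recall the description of a small symplectic blow-up from \cite{MP}. The manifold $X$ is the complex blow-up of the two origins. The form $\omega$ is K\"ahler on the blown-up charts. It equals the original form outside two small balls, which lie over the interiors of $D'$ and $D''$.

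Take $W$ from the Multisection Theorem, and consider the graph of $\tau W$ for a small $\tau>0$ depending on $N$. Over $D'$ and $D''$ it is a complex curve. Its only singularities are two ordinary multiple points at the centers, of multiplicities $m'$ and $m''$. Elsewhere its branches are disjoint and $\calc^1$-close to $F$. Its strict transform $S$ is therefore a closed embedded symplectic surface in $(X,\omega)$. With $E',E''$ denoting the exceptional classes, we have by \eqref{pyth}
\[
[S]=k[F]-m'E'-m''E'',\qquad S^2=-(2x+1).
\]

The classes of the components of $S$ are pairwise orthogonal. They lie in the span of $[F]$, $E'$ and $E''$, which has signature $(1,2)$. Hence at most two components have negative square, and some component $C$ satisfies
\[
C^2\le-\frac{2x+1}{2}\le-\frac k5 .
\]
Since $C$ is an unramified cover of $F$ of degree at most $k$, we have $g(C)-1\le k\,(g(F)-1)$. Letting $N\to\infty$ proves the theorem. \qed

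\subsection{Proof of Corollary C}
Let $(M,\omega)$ be a closed symplectic four-manifold, which we may assume connected. Choose a nearby symplectic form $\omega'$ with rational class and an $\omega'$-compatible structure $J'$ tamed by $\omega$. By Donaldson's theorem \cite{Do}, large divisible multiples of $[\omega']$ are dual to connected surfaces whose tangent planes tend uniformly to $J'$-complex lines. These surfaces are $\omega$-symplectic. Their squares tend to infinity, and by \eqref{genus} so do their genera.

Take such a surface $F$ with $g(F)\ge h$ and $F^2\ge1$. Make $F^2-1$ small blow-ups centered on $F$, and apply Theorem B to the strict transform. \qed

\section{Unbounded Negativity in a Single Structure}\label{s-A}

We shall apply the Multisection Theorem near infinitely many complex curves in one rational surface. Inside a fixed open set these curves will consist of one sheet each, and the sheets will converge to a limit. The modifications of the complex structure can then be given disjoint supports.

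\subsection{From multisections to almost complex structures}
Let $(X,\omega,J_0)$ be a K\"ahler surface and $E\subset T_pX$ a symplectic $2$-plane. Then $T_pX=E\oplus E^{\omega}$, where $E^\omega$ is the symplectic complement. Let $\calj(E)$ be the complex structure which rotates each of the two summands by a right angle, for the K\"ahler metric and the orientation given by $\omega$. It is $\omega$-compatible, preserves $E$ and depends smoothly on $E$. It equals $J_0$ if $E$ is $J_0$-complex.

Suppose that a part of $X$ is a product of a Riemann surface and a disc with coordinate $v$. Consider a field of planes $E=\{dv=A+G\}$, where $A$ and $G$ are forms of types $(1,0)$ and $(0,1)$ on the first factor, depending also on $v$. The tensor $\calj(E)-J_0$ is a smooth function of the point and of the values of $A$ and $G$, and it vanishes for $G=0$. Hence on a compact set, for small $|A|$ and $|G|$,
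\begin{equation}\label{Jest}
\begin{aligned}
|\calj(E)-J_0|&\le K|G|,\\
|\nabla(\calj(E)-J_0)|&\le K\big(|\nabla G|+|G|\,(1+|\nabla A|)\big),
\end{aligned}
\end{equation}
where $K$ does not depend on the plane field.

\begin{lem}\label{extend}
Let $Q$ be a compact bordered Riemann surface with a metric. Let $W$ be a smooth multivalued function on $Q$ with pairwise distinct branches $w_i$ which are holomorphic near $\partial Q$. Suppose that
\[
|w_i|\le C,\qquad|\dbar w_i|\le C,\qquad|\dbar(w_i-w_l)|\le C|w_i-w_l| .
\]
Then there is a $(0,1)$-form $G(z,w)$ on $Q$, smooth in $(z,w)$ and compactly supported in $\operatorname{int}Q\times\{|w|<C+1\}$, such that
\[
G(z,w_i(z))=\dbar w_i(z),\qquad|G|+|\nabla_wG|\le C_1 .
\]
The constant $C_1$ depends only on $C$.
\end{lem}

\begin{proof}
Fix $z_0\in Q$, and identify $(0,1)$-forms near $z_0$ with functions by means of a unit frame. The function $w_i(z_0)\mapsto\dbar w_i(z_0)$ is bounded by $C$ and is $C$-Lipschitz. Extend its real and imaginary parts to $\cc$ with the same bounds. Multiply by a cut-off function which equals $1$ for $|w|\le C+\frac12$ and has compact support in $\{|w|<C+1\}$. Then mollify. We obtain a smooth function $g$ whose $\calc^1$-norm is bounded in terms of $C$, and with $g(w_i(z_0))$ as close as we wish to $\dbar w_i(z_0)$.

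Let $\chi$ be a bump function equal to $1$ near $0$, with support of radius less than $\frac12$ and less than the distances between the branches. For $z$ near $z_0$ the function
\[
g(w)+\sum_i\big(\dbar w_i(z)-g(w_i(z))\big)\,\chi(w-w_i(z))
\]
takes the required values. The sum has $\calc^1$-norm at most $1$ in $w$, provided the mollification is fine enough and $z$ is close enough to $z_0$.

Patch these local solutions by a partition of unity in $z$. Finally, multiply by a cut-off function of $z$ which vanishes near $\partial Q$ and equals $1$ wherever some $\dbar w_i\ne0$. Neither operation increases the bound in $w$.
\end{proof}

\subsection{Lines near a repelling fixed point}
We use the following result.

\begin{thm}[{McMullen \cite[\S7]{Mc}}]
There are ten distinct points on the smooth part of a cuspidal plane cubic such that the blow-up $Y$ of $\cp^2$ at these points has an automorphism preserving the strict transform of the cubic. On the smooth part of the cubic, identified with $\cc$, it acts by an affine map with linear coefficient $\lambda=1.176\ldots$, which is Lehmer's number.
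\end{thm}

We only need that $\lambda>1$. Let $\phi$ be the inverse of this automorphism and let $o$ be the cusp. In a suitable parameter $s$ of the cubic, vanishing at $o$, the map $\phi$ is $s\mapsto\lambda s$. The cotangent space of $Y$ at $o$ is spanned by $s^2$ and $s^3$. So $d\phi(o)$ has the eigenvalues $\lambda^3$ and $\lambda^2$. They are not resonant, and by Poincar\'e's theorem there are holomorphic coordinates at $o$ in which
\[
\phi(u,v)=(\lambda^3u,\lambda^2v).
\]

The ten lines joining $o$ to the blown-up points are distinct. Hence one of these points, say $y_1$, lies on a line through $o$ which is tangent to neither axis. Choose affine coordinates $(\hat u,\hat v)$ on $\cp^2$ which agree with $(u,v)$ to first order at $o$, and such that $y_1$ lies at infinity. The affine lines through $y_1$ are then
\[
\hat v=t\hat u+\mathrm{const},\qquad\text{for some fixed }t\in\cc^* .
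\]

Fix a polynomial $f$ with $2h_2+2$ roots, all simple and all lying in $\{1<|\hat u|<2\}$. Multiply the four coordinates $u,v,\hat u,\hat v$ by one large constant. Then $(u,v)$ are defined near the bidisc $U=\{|u|,|v|\le4\}$ and are there as close to $(\hat u,\hat v)$ as we wish. So we may assume that the curve $\hat v=f(\hat u)$ meets $U\cap\{v=0\}$ in exactly $2h_2+2$ points, transversally, and that these points lie in $\{1<|u|<2\}$.

For $t',c\in\cc$ and $j\in\mathbb N$ let $\ell_j(t',c)\subset Y$ be the strict transform of the line $\hat v=t'\hat u+\lambda^{-3j}c$. A point $(u,v)\in U$ lies on $\phi^j(\ell_j(t',c))$ if and only if $(\lambda^{-3j}u,\lambda^{-2j}v)$ lies on this line. This means that
\[
\lambda^{-2j}v=\lambda^{-3j}(t'u+c)+O(\lambda^{-4j}).
\]
Therefore the \emph{whole} intersection of $\phi^j(\ell_j(t',c))$ with $U$ is given by the equation
\begin{equation}\label{sheet}
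v=\lambda^{-j}\big(t'u+c+O(\lambda^{-j})\big).
\end{equation}
The error term is holomorphic in $(u,v)$, and its bound is locally uniform in $(t',c)$.

\subsection{The surface $X$}
Consider the proper double cover
\[
\cc^2\to\cc^2,\qquad(\hat u,y)\mapsto\big(\hat u,\ f(\hat u)-y^2\big),
\]
branched along $\hat v=f(\hat u)$. It defines a rational map $\cp^2\dashrightarrow Y$. Resolving its indeterminacy gives a smooth rational projective surface $X_0$ and a morphism $q:X_0\to Y$ of degree $2$. Over $U$ this morphism is the double cover above. The point $o$ has two preimages $p_\pm$. \emph{We define $X$ as the blow-up of $X_0$ at $p_+$ and $p_-$.}

Put $P=q^{-1}\{|u|\le3,\ v=0\}$. This is a compact Riemann surface of genus $h_2$ with two boundary circles. By transversality $dv\ne0$ on the Stein manifold $q^{-1}\{|u|<4,\ |v|<r_0\}$ for small $r_0$. By Cartan's Theorem B this manifold carries a holomorphic vector field $Z$ with $dv(Z)=1$. The flow of $Z$ gives a holomorphic embedding of $P\times\Delta_r$ into $X_0$, for some disc $\Delta_r=\{|v|<r\}$. In the coordinates $(z,v)$ of this product we have $u=u(z)+O(v)$. From now on $u$ denotes the function $u(z)$ on $P$.

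Let $\Gamma_j(t',c)\subset X_0$ be the pull-back of $\phi^j(\ell_j(t',c))$ by $q$. By \eqref{sheet} and the implicit function theorem, for large $j$ its intersection with $P\times\Delta_r$ is a single holomorphic graph
\begin{equation}\label{graph}
v=\lambda^{-j}\big(t'u+c+o(1)\big).
\end{equation}
Here $o(1)\to0$ in $\calc^\infty(P)$ as $j\to\infty$.

\subsection{Proof of Theorem A}
Fix a K\"ahler form $\omega$ on $X$.

\step{1}{The model.}
Let $B$ be the double cover of the $u$-sphere with the same branch points as $P$. Then $P=\{|u|\le3\}\subset B$ and $g(B)=h_2$. Let $L$ be the pull-back of $\mathcal O(1)$, so that $\deg L=2$. Over $\{u\ne\infty\}$ its sections are functions.

Let $D_1'',D_2''$ be the two components of $\{|u|\le1\}$, with the coordinate $\zeta=u$ and the trivializing section $1$. Let $D_1',D_2'$ be the two components of $\{|u|\ge2\}$, with the coordinate $\zeta=2/u$ and the trivializing section $u/2$.

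For every odd $N$ the Multisection Theorem gives a $k$-valued function $W$ on $P$ whose branches are
\begin{equation}\label{branches}
a''_lu,\quad b''_l\quad\text{ for }|u|\le1,\qquad\qquad
a'_l,\quad b'_lu/2\quad\text{ for }2\le|u|\le3 .
\end{equation}
On $Q=\{\frac12\le|u|\le3\}\subset P$ it satisfies the hypotheses of Lemma \ref{extend}. The constant $C$ there is independent of $N$, and we may assume that $|w_i|\le C$ on all of $P$.

Fix $\tau>0$ with $\tau(C+1)\le|t|/4$. For large $j$ define a holomorphic embedding
\[
\iota_j:P\times\{|w|\le C+1\}\to P\times\Delta_r,\qquad
\iota_j(z,w)=\big(z,\ \lambda^{-j}(tu+\tau w)\big).
\]
It maps $Q\times\{|w|\le C+1\}$ into the shell
\[
Z_j=Q\times\big\{\,|t|/4\le\lambda^j|v|\le4|t|\,\big\}.
\]
In Steps 2--4 the number $N$ is fixed and $j$ is large depending on $N$.

\step{2}{Closing up the model by lines.}
Let $\Gamma$ be the union of the $k$ curves
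\[
\Gamma_j(t,\ \tau a'_l),\quad1\le l\le m',\qquad\quad
\Gamma_j(t+\tau b'_l/2,\ 0),\quad1\le l\le k-m' .
\]
Those of the first kind come from the pencil of lines through $y_1$, which has no base point on $Y$. Those of the second kind come from the pencil of lines through $o$. In the definition of $\Gamma$ we replace $a'_l,b'_l$ by generic numbers within distance $1/j$ of them. By Bertini's theorem the $k$ curves are then smooth. We may also assume that the lines pass through none of the ten blown-up points, except that those of the first kind pass through $y_1$.

Curves of the first kind are pairwise disjoint. Curves of the second kind meet each other only at $p_\pm$. A line of the first kind, with parameter $a'$, meets a line of the second kind, with parameter $b'$, at the single point where $\hat u=2\lambda^{-3j}a'/b'$. The image of this point under $\phi^j$ has coordinates $\big(2a'/b'+o(1),\,O(\lambda^{-j})\big)$, and $|2a'/b'|<2$. Hence all singular points of $\Gamma$ lie in $\{|u|<\frac73\}\times\Delta_r$.

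By \eqref{graph} and \eqref{branches}, over $2\le|u|\le3$ the branches of $\iota_j^{-1}(\Gamma)$ converge smoothly to those of $W$ as $j\to\infty$. Interpolate between them with a fixed cut-off function. We obtain a $k$-valued function $W^j$ on $P$ which equals $W$ for $|u|\le\frac73$, agrees with $\iota_j^{-1}(\Gamma)$ for $|u|\ge\frac83$, and converges smoothly to $W$. For large $j$ its branches $w_i^j$ are distinct over $Q$.

Let $\bar S\subset X_0$ be the closed immersed surface which equals $\iota_j(\operatorname{graph}W^j)$ in $P\times\Delta_r$ and equals $\Gamma$ elsewhere. It is $J_0$-complex outside $Q\times\Delta_r$. By \eqref{branches} its only singularities are two ordinary points of multiplicity $m''$, at $p_+$ and $p_-$. Its strict transform $S_N\subset X$ is therefore embedded. Moreover
\begin{equation}\label{inshell}
S_N\cap(Q\times\Delta_r)\subset Z_j .
\end{equation}

\step{3}{The self-intersection.}
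The cycle $\bar S-\Gamma$ lies in $P\times\Delta_r$, whose second homology vanishes. Hence
\[
[\bar S]=[\Gamma]=q^*\phi^j_*(kH-m'E_1),
\]
where $H$ is the class of a line and $E_1$ is the exceptional class over $y_1$. Since $q$ has degree $2$, we get from \eqref{pyth}
\begin{equation}\label{square}
S_N^2=2(k^2-m'^2)-2m''^2=-2(2x+1).
\end{equation}

\step{4}{A structure for one surface.}
Apply Lemma \ref{extend} to $W$ on the smaller surface $\{\frac12\le|u|\le\frac73\}$, and extend the resulting form $G^0$ by zero. Let $\chi$ be a bump function equal to $1$ near $0$, with sufficiently small support depending only on $N$. On $Q\times\{|w|\le C+1\}$ put
\begin{align*}
G&=G^0+\sum_i\big(\dbar w^j_i-G^0(z,w_i^j)\big)\,\chi(w-w_i^j),\\
A&=\sum_i\partial w_i^j\;\chi(w-w_i^j).
\end{align*}
The plane field $dw=A+G$ is tangent to the graph of $W^j$. The sum in the formula for $G$ is supported over $\frac73\le|u|\le\frac83$ and tends to zero in $\calc^1$ as $j\to\infty$. So for large $j$ the form $G$ has compact support in the interior of its domain, and $|\nabla_wG|\le C_1+1$. The $\calc^1$-norms of $A$ and $G$ are bounded in terms of $N$ alone.

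The map $\iota_j$ carries this plane field to $E=\{dv=A_j+G_j\}$, where
\[
A_j=\lambda^{-j}(t\,du+\tau A),\qquad G_j=\lambda^{-j}\tau G,\qquad w=(\lambda^jv-tu)/\tau .
\]
Differentiating in the coordinates $(z,v)$ we find, with a constant $C_N$ independent of $j$,
\[
|\nabla_vG_j|\le C_1+1,\qquad
|A_j|+|G_j|+|\nabla_zG_j|\le C_N\lambda^{-j},\qquad
|\nabla A_j|\le C_N .
\]

Define $J_N=\calj(E)$ on the domain of $E$ and $J_N=J_0$ elsewhere. This is a smooth $\omega$-compatible structure on $X$. The tensor $J_N-J_0$ is supported in $Z_j$, and $S_N$ is $J_N$-complex. By \eqref{Jest}, for all sufficiently large $j$,
\begin{equation}\label{JN}
\|J_N-J_0\|_{\calc^0}\le2^{-N}\eps,\qquad\|\nabla(J_N-J_0)\|_{\calc^0}\le C_2 .
\end{equation}
The constant $C_2$ does not depend on $N$, because $C_1$ does not.

\step{5}{One structure for all surfaces.}
For each odd $N$ choose $j=j(N)$ as above, growing so fast that the shells $Z_{j(N)}$ are pairwise disjoint. Put
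\[
J=J_0+\sum_N(J_N-J_0).
\]
At each point $J$ equals $J_0$ or one of the $J_N$. So it is an $\omega$-compatible almost complex structure, and $\|J-J_0\|_{\calc^0}<\eps$. The series converges uniformly. Its terms have disjoint supports, so by \eqref{JN} its partial sums have gradient at most $C_2$. Hence $J$ is Lipschitz-continuous. The shells accumulate only on $Q\times\{0\}$, and $J$ is smooth outside this set.

By \eqref{inshell} the surface $S_N$ meets no shell other than $Z_{j(N)}$. Thus $J=J_N$ along $S_N$, and every $S_N$ is $J$-complex.

The components of $S_N$ are disjoint, so at most $b_2(X)$ of them have negative square. By \eqref{square} one of them has square at most $-2(2x+1)/b_2(X)$. This tends to $-\infty$ as $N\to\infty$, and Theorem A is proved. \qed

\section{Examples and Open Questions}

\begin{exmp}
Let $F$ be a smooth plane curve of degree $d$ with $(d-1)(d-2)/2\ge h$. Make $d^2+1$ small blow-ups centered on $F$. By the proof of Theorem B, for every odd $N$ the class
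\[
k\,(dH-E_1-\dots-E_{d^2-1})-m'E_{d^2}-m''E_{d^2+1}
\]
in $\cp^2\#(d^2+1)\overline{\cp}{}^2$ is represented by an embedded symplectic surface, possibly disconnected, of square $-(2x+1)$. The symplectic form is the same for all $N$. For the integrable structure, every effective divisor in such a class contains the strict transform of $F$, as in Example \ref{ex-line}.
\end{exmp}

\begin{rema}
The curves of Theorem A behave in other respects like negative curves on an algebraic surface. By positivity of intersections \cite[Theorem B]{IS}, an effective $J$-complex cycle homologous to $C_i$ must contain $C_i$. Comparing areas, we see that it equals $C_i$.

By \eqref{genus}, every $J$-complex curve satisfies $C^2\ge-2-K\omega[C]$ with $K=K(X,\omega,J)$. So negativity can grow at most linearly with the area. In Theorem B it does grow linearly, since there $C^2\le-k/5$ and $\omega[C]\le k\,\omega[F]$.
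\end{rema}

In the proof of Theorem A the Lipschitz constants of the modifications stay bounded, but nothing makes them tend to zero.

\begin{quest}
Does bounded negativity fail for some almost K\"ahler structure of class $\calc^1$? Does it fail for one of class $\calc^\infty$?
\end{quest}

\begin{quest}
What is the least possible value of $h$ in Theorem B? What is the least $n$ for which $\cp^2\#n\overline{\cp}{}^2$, with some fixed symplectic form, contains connected symplectic surfaces of arbitrarily negative square?
\end{quest}

Our construction uses the handles of $F$ in an essential way, and the genus of the surfaces in Theorem B grows with their negativity.

\begin{quest}
Let $(X,\omega)$ be a closed symplectic four-manifold and $g\ge0$ an integer. Is the self-intersection of connected embedded symplectic surfaces of genus $g$ in $X$ bounded from below?
\end{quest}

\end{document}
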